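\documentclass[a4paper]{article}
\usepackage[hidelinks]{hyperref}
\usepackage{mathtools,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathbf 1}
\newcommand{\HH}{\mathcal H}
\newcommand{\XX}{\mathcal X}
\newcommand{\WW}{\mathcal W}
\newcommand{\Act}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Eyring--Kramers law for the undamped cubic Klein--Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study how long radial solutions of the focusing cubic Klein--Gordon equation on $\R^3$ stay in their potential well when the initial data is thermal. The equation has neither noise nor damping. We prove that the escape time becomes exponentially distributed at low temperature, with exactly the rate given by transition state theory, prefactor included. The main step is to show that the deterministic flow forgets a visit to the saddle, with estimates that hold over exponentially long times.
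\end{abstract}

\section{Introduction}

The subject of this article is the \emph{focusing cubic Klein--Gordon equation}
\begin{equation}\label{eq:NLKG}
\partial_{tt}u-\Delta u+u=u^3 \tag{NLKG}
\end{equation}
for radial functions on $\R^3$. It is the hyperbolic $\phi^4$ model with potential $u^2/2-u^4/4$, and its Hamiltonian is
\[
H(u,\dot u)=\tfrac12\norm{\dot u}_2^2+\tfrac12\norm u_{H^1}^2-\tfrac14\norm u_4^4 .
\]
The zero function lies at the bottom of a potential well. The lowest passes out of the well are $\pm Q$, where $Q$ is the positive radial decaying solution of $-\Delta Q+Q=Q^3$. Their height is $E\coloneqq H(Q,0)$.

Thermal data at inverse temperature $\beta$ is sampled from the centred Gaussian measure $P_\beta$ under which $u$ and $\dot u$ are independent, with covariances $\beta^{-1}(1-\Delta)^{-1}$ and $\beta^{-1}$ on $L^2_{\mathrm{rad}}(\R^3)$. As $\beta\to\infty$, this is asymptotically the Gibbs measure restricted to the well. The data has small amplitude but infinite energy, so incoming radiation may eventually push the solution over a pass. When does that happen?

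For systems driven by noise, the answer is the \emph{Eyring--Kramers law} \cite{Ey,Kr,La}. The escape time is exponential, and its rate is $e^{-\beta E}$ times a ratio of determinants. Eyring's derivation, \emph{transition state theory} (TST), concerns Hamiltonian systems. It computes the equilibrium flux through the pass and identifies this flux with the escape rate.

The flux is a static quantity, but the identification is a hypothesis about the dynamics. It requires that a trajectory which has fallen from the pass into the well waits as long for its next escape as any other trajectory. Without noise, nothing obvious erases the memory of the first visit. We prove this hypothesis for \eqref{eq:NLKG}.

\subsection{Previous literature}

Rigorous Eyring--Kramers laws are known for reversible diffusions \cite{BEGK}, for parabolic stochastic PDEs \cite{BG,BDW,BD}, and for underdamped Langevin dynamics \cite{LRS}. These proofs rely on the stochastic forcing.

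For deterministic wave equations with Gibbs data, Newhall and Vanden-Eijnden \cite{NV} computed the flux in one dimension. Barashkov and Laarne computed it in two and three dimensions. In two dimensions they also showed that almost every crossing of the saddle leads from one well to the other:

\begin{theorem}[{\cite[Theorem 1.9]{BL}}]
For the renormalized double-well wave equation on a two-dimensional torus of side less than $2\pi$, the expected number of transitions per unit time equals the TST flux up to a relative error $O(\beta^{-1/4+\eps})$, uniformly in the frequency truncation.
\end{theorem}

An expected frequency does not determine a waiting time, since transitions could come in rare bursts. That the two agree, and that the transitions become Markovian, is stated as an expectation in \cite[Remark 2.1]{BL}. The same question is debated in the physics of false vacuum decay. Simulations without a heat bath have found rates well below the equilibrium prediction \cite{PSS}; see also \cite{HG,GHSS}. The idea that a field can serve as the bath goes back to models with an exactly linear reservoir \cite{Po,JP}.

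Gibbs measures for radial wave equations in three dimensions were studied in \cite{BT,BB,Xu}. Finite-energy solutions of \eqref{eq:NLKG} were classified below the energy $E$ in \cite{PS,IMN}, and slightly above it by Nakanishi and Schlag \cite{NS}. The last of these works is our deterministic input.

\subsection{Outline of results}

On radial functions, $L_+\coloneqq1-\Delta-3Q^2$ has no kernel and exactly one negative eigenvalue $-\lambda^2$ \cite[Section 2]{NS}. Let $\rho>0$ be the normalized eigenfunction. The TST rate is
\begin{equation}\label{eq:rate}
\Gamma\coloneqq\frac{\lambda}{\pi}\,
\bigl|\det\bigl(1-3Q(1-\Delta)^{-1}Q\bigr)\bigr|^{-1/2}e^{-\beta E},
\end{equation}
where the Fredholm determinant is taken on $L^2_{\mathrm{rad}}$. Each of the two saddles contributes half of $\Gamma$.

\begin{theorem}\label{thm:main}
Fix $M>\norm Q_4$. Let $u$ solve \eqref{eq:NLKG} with data sampled from $P_\beta$, and set $\tau\coloneqq\inf\{t\ge0\colon\norm{u(t)}_4\ge M\}$. Then $u$ exists up to time $\tau$, and
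\[
\lim_{\beta\to\infty}\mathbb P(\Gamma\tau>t)=e^{-t}\qquad\text{for every }t\ge0 .
\]
The same holds for the data $\beta^{-1/2}x$, where $x$ has any fixed law absolutely continuous with respect to $P_1$.
\end{theorem}

We have not found in the literature a proof of such a law for a Hamiltonian PDE. Our second result is the dynamical hypothesis of TST itself. The dividing surface and the flux are defined in Section~\ref{sec:flux}.

\begin{theorem}\label{thm:return}
Sample the data from the normalized equilibrium flux into the well, and let $\sigma$ be the time at which the solution leaves the well again. Then $\Gamma\sigma$ converges in law to a standard exponential variable.
\end{theorem}

The proof compares a solution started at the saddle with one started in the well, in the same radiation field. Their difference solves a linear equation with a time-dependent potential of size $u^2$. Because $u$ is typically of size $\beta^{-1/2}/|x|$, this is a small inverse-square potential. It is interrupted by exponentially many large fluctuations, each of which may amplify the difference.

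Section~\ref{sec:tst} computes the flux and shows that each fluctuation has energy at most slightly above $E$. Section~\ref{sec:linear} proves local decay for the linear equation when the large fluctuations are sparse. Section~\ref{sec:corr} deduces this sparseness from \cite{NS}. In Section~\ref{sec:exp} we conclude that the two solutions escape at nearly the same time. Hitting times and return times then have the same limit law, which forces it to be exponential. This last principle is borrowed from ergodic theory \cite{HSV,HLV}.

\subsection{Further directions}

Three questions are not settled here.
\begin{itemize}
\item Does the law hold without radial symmetry, or on a compact domain? We use both the escape of radiation and the decay of radial thermal fields. In particular, we do not prove the expectation of \cite{BL} on the torus.
\item Does the solution blow up soon after $\tau$? We only show that it leaves every fixed ball of $L^4$.
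\item Does $\Gamma\,\E\tau$ converge to $1$? We prove convergence in law, but not uniform integrability.
\end{itemize}

\subsection{Notation}

\begin{itemize}
\item All functions are radial, with radius $r$. Norms and inner products are taken on $\R^3$, and $\HH\coloneqq H^1_{\mathrm{rad}}\times L^2_{\mathrm{rad}}$. From now on $x$ denotes a state $(u,\dot u)$.
\item $S(t)x$ is the free Klein--Gordon wave with data $x$. The function $Kf$ solves $(\partial_{tt}-\Delta+1)Kf=f$ with zero data at the initial time.
\item For $j\in\mathbb Z$ we set $A_j\coloneqq[2^j,2^{j+1}]$, $[f]_{j,p}\coloneqq(2^{-j}\int_{A_j}|f|^p\dd r)^{1/p}$ and $|f|_j\coloneqq2^j[f]_{j,6}$. On a given time interval,
\[
\norm w_X\coloneqq\sup_j2^{j/2}\norm{[w]_{j,3}}_{L^2_t},\qquad
\norm f_Y\coloneqq\sup_j2^{5j/2}\norm{[f]_{j,3/2}}_{L^2_t}.
\]
\item $s_*\coloneqq\norm Q_4$ and $d(u)\coloneqq\min_\pm\norm{u\mp Q}_4$. Near $\pm Q$ we write $y\coloneqq\pm u-Q$ and $q\coloneqq\ip{y,\rho}$.
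\item $\ip r\coloneqq(1+r^2)^{1/2}$. The constants $c$, $C$ and those in $\lesssim$ do not depend on $\beta$ or on the parameter $\eps$ of Section~\ref{sec:conc}. We always take $\beta$ large. ``With high probability'' means with probability tending to $1$.
\end{itemize}

\section{Preliminaries}

We use the Cameron--Martin formula, Fernique's theorem and Borell's isoperimetric inequality; see \cite{Bo}. The Cameron--Martin space of $P_1$ is $\HH$.

\subsection{The flow and its invariant measure}

Let $m(r)\coloneqq\min(r^{2/5},r^{1/10})$ and $\norm u_m\coloneqq\sup_r r|u(r)|/m(r)$. Then $\norm u_4\lesssim\norm u_m$. Our phase space $\XX$ consists of the data $x$ for which $rS(t)x/(\ip tm(r))$ belongs to $C_0(\R\times(0,\infty))$, with the supremum norm. It is a separable Banach space, and the free flow acts boundedly on it.

We call $u$ \emph{tame with constant $C$} on a time interval if $\norm{u(t)}_m\le C$ and
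\[
|ru(t,r)-r'u(t',r')|\le C\ip r^{1/10}(|t-t'|+|r-r'|)^{1/5}
\quad\text{for }|t-t'|,|r-r'|\le1 .
\]
For tame functions there is $\kappa>0$ such that, on any unit time interval $I$,
\begin{equation}\label{eq:interp}
\norm{u(t)-u(t')}_4\lesssim|t-t'|^\kappa,\qquad
\sup_{t\in I}\norm{u(t)}_4\lesssim\norm u_{X(I)}^\kappa .
\end{equation}
Indeed, the region $r\notin[1/R,R]$ contributes $O(R^{-3/20})$ to the $L^4$ norm. On $[1/R,R]$ the H\"older bound gives both inequalities in the supremum norm, with some positive exponent and a factor $R^C$. One then optimizes in $R$.

Let $N(x)$ be the sum of $\norm x_\XX$, of $\sup_{|t|\le1}\sup_j|S(t)x|_j$, and of the least tameness constant of $S(t)x$ on $[-1,1]$.

\begin{lemma}\label{lem:gauss}
We have $P_\beta(N>s)\lesssim e^{-c\beta s^2}$. For $h\in\HH$ we have $N(h)\lesssim\norm h_\HH$ and $|S(t)h|_j\lesssim2^{-|j|/6}\norm h_\HH$.
\end{lemma}
\begin{proof}
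Under $P_1$, the function $rS(t)x$ is a multiple of $Z(t,r)-Z(t,-r)$, where $Z$ is the stationary Gaussian Klein--Gordon field on the line. The increments of $Z$ have variance $O(|t-t'|+|r-r'|)$. Hence its $C^\alpha$ norms on unit squares, $\alpha<1/2$, grow more slowly than any power. The averages of $\sup_{|t|\le1}|Z(t,\pm r)|^6$ over $A_j$, $j\ge0$, are bounded by the ergodic theorem. So $N$ is almost surely finite, and Fernique's theorem applies.

For $h\in\HH$, the function $v=rS(t)h$ vanishes at $r=0$, and $(v,\partial_tv)$ is bounded in $H^1(\R_+)\times L^2(\R_+)$. One-dimensional Sobolev inequalities give the other claims.
\end{proof}

To have a global flow, we modify the equation beyond the level $M$. Let $\Psi$ be smooth, nondecreasing and eventually constant, with $\Psi(s)=s$ for $s\le(M+1)^4/4$. Set $V(u)\coloneqq\Psi(\norm u_4^4/4)$ and consider
\begin{equation}\label{eq:trunc}
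\partial_{tt}u-\Delta u+u=\Psi'(\norm u_4^4/4)\,u^3 .
\end{equation}
This agrees with \eqref{eq:NLKG} up to time $\tau$. Its energy is $\tilde H(x)\coloneqq\frac12\norm x_\HH^2-V(u)$, and its Gibbs measure is
\[
\mu\coloneqq e^{\beta V}P_\beta\ge P_\beta .
\]
We do \emph{not} normalize $\mu$. Unless stated otherwise, a trajectory is a solution of \eqref{eq:trunc}.

\begin{lemma}\label{lem:flow}
Equation \eqref{eq:trunc} generates a global reversible flow $\Phi_t$ on $\XX$ that preserves $\mu$. It also preserves $\HH$ and conserves $\tilde H$ there. For bounded data and bounded times, $x\mapsto u(t)$ is Lipschitz from $\XX$ to $\norm\cdot_m$. If $N(x)\lesssim1$, then on $[-1,1]$ the solution is tame with constant $CN(x)$, and $|u(t)-S(t)x|_j\lesssim2^{-2|j|/5}N(x)$.
\end{lemma}
\begin{proof}
We have $rKf(t,r)=\int_0^t\!\int_0^\infty G(t-s,r,r')\,r'f(s,r')\dd r'\dd s$, where
\[
G(t,r,r')=g(t,r-r')-g(t,r+r'),\qquad g(t,r)=\tfrac12J_0\bigl(\sqrt{t^2-r^2}\bigr)\I_{|r|<t}.
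\]
Standard bounds on the Bessel functions $J_0$ and $J_1$ give $|G|\le1$ and
\begin{align}
|G|&\lesssim\I_{|t-r|<r'<t+r}+rr'\I_{r+r'\le t},\notag\\
|G|&\lesssim\min\bigl(\ip t^{-1/2},rr'\ip t^{-3/2}\bigr)\qquad\text{for }t\ge2(r+r').\label{eq:Gtail}
\end{align}
Integrating the first bound separately for $t\ge2r$ and $t<2r$, we get
\begin{align}
\norm{G(t,r,r')\,m(r')/r'}_{L^2(\mathrm dr')}&\lesssim m(r)\bigl(t^{-1/2}+|t-r|^{-1/2}\bigr)\quad\text{for }t\le\tfrac12,\label{eq:G2}\\
\norm{G(t,r,r')\,m(r')^3/r'^2}_{L^1(\mathrm dr')}&\lesssim\min(r^{1/2},1)\bigl(t^{-3/10}+t^{1/2}\bigr).\label{eq:G1}
\end{align}
(For $r\ge1$ it suffices to use $|G|\le\I_{|r-r'|<t}$.) By \eqref{eq:G2} and Cauchy--Schwarz,
\[
\sup_{t\le T}\norm{K(u_1u_2u_3)}_m\lesssim T^{1/2}\sup_{t\le T}\norm{u_1}_4\norm{u_2}_4\norm{u_3}_m .
\]
This gives local existence, uniqueness and Lipschitz dependence. The nonlinearity vanishes when $\norm u_4$ is large, so it also gives $\norm{u(t)}_m\lesssim\norm x_\XX$ for a time that depends only on $\Psi$. By \eqref{eq:G1} the state remains in $\XX$, and we can iterate.

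The source $ru^3$ is $O(m^3/r^2)$, and the integral of this function over an interval of length $l\le1$ is $O(l^{1/5})$. This gives tameness and the bound on $u-S(t)x$. The statement about $\HH$ is the usual subcritical energy theory.

For invariance, first replace $V$ by $V_n=V\circ T_n$. Here $T_n$ is a symmetric finite-rank approximate identity, built from smooth averages over thin shells in $\{1/n\le r\le n\}$. The corresponding flow is the Lie--Trotter limit of the free flow, which preserves $P_\beta$, and of the kicks $\dot u\mapsto\dot u+s\nabla V_n(u)$. By the Cameron--Martin formula, the Jacobian of the product with respect to $P_\beta$ tends to
\[
\exp\Bigl(-\beta\int_0^t\ip{\nabla V_n(u),\dot u}\dd s\Bigr)=e^{\beta V_n(u(0))-\beta V_n(u(t))}.
\]
By Fatou's lemma the image of $e^{\beta V_n}P_\beta$ is at most $e^{\beta V_n}P_\beta$. The masses agree, so the measures agree. As $n\to\infty$, the densities converge boundedly and the flows converge by \eqref{eq:G2} and \eqref{eq:G1}.
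\end{proof}

\subsection{Solutions of finite energy}

Recall that $s_*^4=4E$ and $s_*\norm f_4\le\norm f_{H^1}$. Radial sequences that are extremizing for this inequality, with $\norm f_4\to s_*$, accumulate only at $\pm Q$ \cite[Section 2]{NS}. We fix a small $\delta_0>0$, in particular with $s_*+2\delta_0<M$.

\begin{lemma}\label{lem:geom}
For each $a'>0$ there are $b,\delta>0$ with the following property. If $H(f,0)\le E+\delta$ and $d(f)\ge a'$, then $|\norm f_4-s_*|\ge b$. If in addition $d(f)\le2\delta_0$, then $|q|\gtrsim d(f)$, and $q$ has the sign of $\norm f_4-s_*$.
\end{lemma}
\begin{proof}
If the first claim failed, we would get an extremizing sequence that stays away from $\pm Q$.

For the second, expanding $H$ gives $\ip{L_+y,y}\lesssim\delta_0\norm y_4^2$ once $\delta$ is small. The form $L_+$ is coercive on $\rho^\perp$, so $|q|\gtrsim\norm y_{H^1}$. It is also coercive on $(Q^3)^\perp$, because $L_+Q=-2Q^3$ gives $\ip{L_+^{-1}Q^3,Q^3}<0$. Along the segment from $y$ to $q\rho$ the form decreases, so it stays below $C\delta_0q^2$. Hence $|\ip{Q^3,\cdot}|\gtrsim|q|$ on this segment. As $\ip{Q^3,\rho}>0$, the sign of $\ip{Q^3,y}$ is that of $q$. Finally, $\norm f_4^4-s_*^4=4\ip{Q^3,y}+O(q^2)$.
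\end{proof}

Nakanishi and Schlag use a function $d_Q$ comparable to the $\HH$-distance from $\pm(Q,0)$. They also use a sign $\mathfrak S$, which equals $-\operatorname{sign}q$ near $\pm Q$ and the sign of $\norm f_{H^1}^2-\norm f_4^4$ away from $\pm Q$, with $\operatorname{sign}0=1$.

\begin{theorem}[{\cite[Theorem 1.2 and Sections 4 and 6]{NS}}]\label{thm:NS}
There is $R_*>0$ such that the following holds for small $\delta$, for $C\sqrt\delta\le R\le R_*$, and for radial solutions of \eqref{eq:NLKG} with energy at most $E+\delta$.
\begin{itemize}
\item The set of times where $d_Q<R$ is an interval, and $\mathfrak S$ is locally constant outside it.
\item A stay in $\{R\le d_Q\le R_*\}$ lasts at most $C(R)$.
\item If $d_Q\ge R_*$ and $\mathfrak S=1$ from some time on, then the solution is global from that time on, with $L^3_tL^6_x$ norm bounded by a fixed constant.
\end{itemize}
\end{theorem}

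\begin{lemma}\label{lem:NS}
There is $a\in(0,\delta_0/2)$ such that, for small $\delta$, every radial solution $\varphi$ of \eqref{eq:NLKG} with energy at most $E+\delta$ has the following properties.
\begin{enumerate}
\item[(i)] If $d(\varphi)\le a$ at two times, then $d(\varphi)<\delta_0/2$ between them.
\item[(ii)] If $d(\varphi)\ge a/4$ and $\norm\varphi_4<s_*$ on an interval $I$, then
$\norm\varphi_{X(I)}+\int_I\norm\varphi_4^4\dd t\lesssim1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Expanding $H$ around $\pm Q$ gives $d\lesssim d_Q\lesssim\sqrt\delta+d+d^2$. So (i) follows from the first part of Theorem~\ref{thm:NS}.

In (ii) we have $\mathfrak S=1$ on $I$, by the Sobolev inequality and Lemma~\ref{lem:geom}. The part of $I$ where $d_Q<R_*$ is an interval of bounded length. The third part of the theorem applies to the rest of $I$, forwards or backwards in time. As $\varphi$ is bounded in $\HH$ on $I$, we get $\norm\varphi_{L^3_tL^6_x}\lesssim1$. The Strichartz estimate with source in $L^1_tL^2_x$ \cite[Section 3]{NS} then bounds $\norm\varphi_{L^2_tL^6_x}$. By H\"older's inequality, $\norm\varphi_X\lesssim\norm\varphi_{L^2_tL^6_x}$ and $\norm\varphi_4^4\le\norm\varphi_2\norm\varphi_6^3$.
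\end{proof}

We fix this $a$. We then fix $b<\delta_0$ and $\delta<1$ so that Lemma~\ref{lem:NS} holds, Lemma~\ref{lem:geom} holds with $a'=a/4$, and $4\delta<(s_*+b)^4-s_*^4$.

\section{Transition state theory}\label{sec:tst}

\subsection{Expected transition frequency}\label{sec:flux}

For a level $\eta\in[\beta^{-3/4},4\beta^{-3/4}]$, the \emph{well} and the \emph{dividing surface} are
\[
\WW_\eta\coloneqq\{d>\delta_0/2,\ \norm u_4<s_*\}\cup\{d<\delta_0,\ q<-\eta\},\qquad
\Sigma_\eta\coloneqq\{d<\delta_0/2,\ q=-\eta\}.
\]
Let $\sigma_\eta\coloneqq\inf\{t>0\colon u(t)\notin\WW_\eta\}$, so that $\sigma_\eta\le\tau$. Near the saddles $q(t)$ is $C^2$, and
\begin{equation}\label{eq:q}
\ddot q=\lambda^2q+\ip{3Qy^2+y^3,\rho}=\lambda^2q+O(d^2).
\end{equation}

The outward and inward \emph{flux measures} $\nu_\eta^\pm$ are obtained by disintegrating $\max(\pm\dot q,0)\,\I_{d<\delta_0/2}\,\mu$ with respect to Lebesgue measure in $q$, at $q=-\eta$. The area formula and the invariance of $\mu$ give Rice's formula: for measurable $F\ge0$,
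\begin{equation}\label{eq:rice}
\int\sum_{t>0\colon u(t)\in\Sigma_\eta,\ \pm\dot q(t)>0}F(t,\Phi_tx)\dd\mu(x)=\int_0^\infty\!\!\int F(t,x)\dd\nu_\eta^\pm(x)\dd t .
\end{equation}
This holds for almost every $\eta$. By Sard's lemma, for almost every $\eta$ there are almost surely no tangential crossings. We only use such levels. In Theorem~\ref{thm:return}, the data has the normalized law $\nu_\eta^-$ for such a level $\eta\in[2\beta^{-3/4},3\beta^{-3/4}]$, and $\sigma=\sigma_\eta$.

Let $F(t,x)$ indicate that $t\le T$ and that the trajectory of $x$ lies in $\WW_\eta$ during $[-t,0)$. Time reversal exchanges $\nu^+_\eta$ and $\nu^-_\eta$, so \eqref{eq:rice} becomes
\begin{equation}\label{eq:hitreturn}
\mu\bigl(u(0)\in\WW_\eta,\ \sigma_\eta\le T,\ u(\sigma_\eta)\in\Sigma_\eta\bigr)=\int(\sigma_\eta\wedge T)\dd\nu_\eta^- .
\end{equation}

\begin{lemma}\label{lem:flux}
As $\beta\to\infty$, the following hold.
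\begin{enumerate}
\item[(i)] The total variation distance between $\I_{\WW_\eta}\mu$ and $P_\beta$ tends to zero.
\item[(ii)] The mass of $\nu_\eta^\pm$ is $(1+o(1))\Gamma$. Under the normalized measures, with high probability $|\dot q|\ge\beta^{-2/3}$ and $x$ is within $\beta^{-2/5}$ of a saddle in $\XX$.
\item[(iii)] Let $x$ have the normalized law $\nu_\eta^-$, or be one of the initial data in Theorem~\ref{thm:main}. For every $p>0$ and large $\beta$, it can be coupled with $x'\sim P_\beta$ so that $\norm{\ip r^2(x-x')}_\HH\lesssim1$ with probability at least $1-p$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Write $u=\beta^{-1/2}\tilde u$. On $\WW_\eta$ we have $\beta V(u)\le\frac14(s_*+\delta_0)^2\norm{\tilde u}_4^2$. By the Borell and Sobolev inequalities, $\exp(\alpha\norm{\tilde u}_4^2)$ is $P_1$-integrable for $\alpha<s_*^2/2$. Since $\beta V(u)\to0$ for fixed $\tilde u$, dominated convergence gives the claim.

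(ii) By symmetry we consider the saddle $Q$. Write $x=(Q,0)+\beta^{-1/2}(f,\dot f)$. For $d\le2\delta_0$, the Cameron--Martin formula gives
\begin{equation}\label{eq:CM}
\mathrm d\mu=e^{-\beta E}\exp\Bigl(\tfrac32\ip{Q^2,f^2}+\beta^{-1/2}\ip{Q,f^3}+\tfrac1{4\beta}\norm f_4^4\Bigr)\dd P_1(f,\dot f).
\end{equation}
The last two terms in the exponent are $O(\delta_0\norm f_4^2)$.

Choose an orthonormal basis $(e_i)$ of $\HH$ with $\ip r^2e_i\in\HH$ and with $e_1$ proportional to $((1-\Delta)^{-1}\rho,0)$. The coordinates $\xi_i$ of $(f,\dot f)$ are independent standard Gaussians under $P_1$, and $\xi_1$ is a multiple of $\ip{f,\rho}$. On $\Sigma_\eta$ the coordinate $\xi_1$ is fixed at a value $O(\beta^{-1/4})$. The density of the other coordinates under $e^{\beta E}\nu_\eta^\pm$ converges pointwise. It also converges in $L^1$, because $L_+$ is coercive on $\rho^\perp$ and Fernique's theorem absorbs the term $O(\delta_0\norm f_4^2)$.

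The powers of $\beta$ from $\dot q$ and from the density of $q$ cancel. Since $Q(1-\Delta)^{-1}Q$ is trace class on radial functions, the limiting mass is
\[
\frac1{\sqrt{2\pi}}\lim_{n\to\infty}\sqrt{\frac n{2\pi}}\int e^{\frac32\ip{Q^2,f^2}-\frac n2\ip{f,\rho}^2}\dd P_1
=\frac1{2\pi}\lim_{n\to\infty}\sqrt{\frac{n}{D\,(1-n/\lambda^2)}},
\]
where $D<0$ is the determinant in \eqref{eq:rate}. This equals $\lambda|D|^{-1/2}/(2\pi)$, as required. The remaining claims follow from the $L^1$ convergence.

(iii) A density with respect to $P_1$ is approximated in $L^1$ by its conditional expectations given $\xi_1,\dots,\xi_n$. A sample from such an approximation is obtained from a sample of $P_1$ by redrawing $n$ coordinates. So outside an event of probability $p/2$, the difference $x-x'$ is a combination of $e_1,\dots,e_n$, plus $\pm(Q,0)$ in the first case. The coefficients tend to zero in probability, and $Q$ decays exponentially.
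\end{proof}

\subsection{Concentration of measure}\label{sec:conc}

Let $\eps>0$ be small. It is chosen after all other constants, but it does not depend on $\beta$. Set $\ell\coloneqq e^{c_0\beta}$, where $c_0\in(0,E)$ is small depending on $\eps$.

\begin{definition}
A state $z$ is \emph{quiet} if $N(\Phi_nz)\le\eps$ for all integers $0\le n\le\ell+2$. A state $x$ is \emph{good} if
\begin{equation}\label{eq:decomp}
x=z+h,\qquad z\text{ quiet},\qquad h\in\HH,\qquad\tilde H(h)\le E+\delta,
\end{equation}
and its trajectory satisfies, for $|t|\le1$,
\begin{equation}\label{eq:cone}
d\le\delta_0\quad\Longrightarrow\quad d\le C_1|q|+\beta^{-2/5}.
\end{equation}
Here $C_1$ is a large constant independent of $\delta_0$. A trajectory is \emph{regular} on an interval if each time in the interval is within distance $1$ of a time at which the state is good.
\end{definition}

Since $V$ is bounded, \eqref{eq:decomp} implies $\norm h_\HH+N(x)\lesssim1$.

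\begin{lemma}\label{lem:good}
A sample of $P_\beta$ is quiet with high probability, and
\[
\mu(x\text{ is not good})\le e^{-\beta E-c\beta^{1/5}}=o(\Gamma).
\]
\end{lemma}
\begin{proof}
Consider the first integer $n$ with $N(\Phi_nz)>\eps$. If $n\ge1$, then $\norm{u(n)}_4\lesssim\eps$ by Lemma~\ref{lem:flow}. By invariance of $\mu\ge P_\beta$ and Lemma~\ref{lem:gauss},
\[
P_\beta(z\text{ is not quiet})\lesssim\ell\,e^{C\beta\eps^4-c\beta\eps^2}\longrightarrow0 .
\]

Take a compact set of quiet states with probability at least $1/2$, and let $\varrho(x)$ be the $\HH$-distance to it. Borell's inequality gives $P_\beta(\varrho>s)\le e^{-\beta s^2/2}$. Splitting the bounded range of $V$ into intervals of length $\delta/4$, we obtain
\[
\mu\bigl(\varrho^2/2>E+\delta/2+V\bigr)\lesssim e^{-\beta(E+\delta/4)} .
\]
Outside this event \eqref{eq:decomp} holds, because removing $z$ changes $V$ by $O(\eps)$.

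For \eqref{eq:cone} we use \eqref{eq:CM}. The weight $\exp(\frac32\ip{Q^2,f^2}-\lambda^2\ip{f,\rho}^2)$ turns $P_1$ into a multiple of a Gaussian measure, since $L_++2\lambda^2\rho\otimes\rho$ is coercive. On the event $C_1|q|\le d\le2\delta_0$, the rest of the exponent is at most $(\lambda^2C_1^{-2}+C\delta_0)\norm f_4^2$. Fernique's theorem therefore gives
\[
\mu\bigl(\max(C_1|q|,\tfrac12\beta^{-2/5})\le d\le2\delta_0\bigr)\lesssim e^{-\beta E-c\beta^{1/5}} .
\]
Apply this on a time grid of mesh $\beta^{-C}$ in $[-1,1]$. When \eqref{eq:decomp} holds the trajectory is tame, so \eqref{eq:interp} covers the times in between.
\end{proof}

\begin{lemma}\label{lem:regular}
A regular trajectory has the following properties.
\begin{enumerate}
\item[(i)] It is tame with a fixed constant, and $|u(t)|_j\lesssim\eps+2^{-|j|/6}$.
\item[(ii)] If $d\ge a/2$, then $|\norm u_4-s_*|\ge b/2$. If in addition $d\le\delta_0$, then $|q|\gtrsim a$ and $q$ has the sign of $\norm u_4-s_*$.
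\item[(iii)] If $d\le\delta_0$ and $|q|\ge\beta^{-3/4}$, then $\ddot q/q\ge\lambda^2/2$.
\item[(iv)] It can leave $\WW_\eta$ only through $\Sigma_\eta$, and $d\lesssim\beta^{-2/5}$ whenever it is on $\Sigma_\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from \eqref{eq:decomp} and Lemmas~\ref{lem:gauss} and~\ref{lem:flow}. Within unit time of a good state, $u$ is $O(\eps)$-close in $L^4$ to the trajectory of $h$. So Lemma~\ref{lem:geom} gives (ii). By \eqref{eq:cone}, the error in \eqref{eq:q} is $O(C_1^2\delta_0|q|+\beta^{-4/5})$, which gives (iii). By (ii) the trajectory cannot reach the boundary of $\WW_\eta$ where $d\ge\delta_0/2$. With \eqref{eq:cone} this gives (iv).
\end{proof}

\begin{lemma}\label{lem:palm}
For fixed $T$, a trajectory started from $P_\beta$ is regular on $[0,T/\Gamma]$ with high probability. A trajectory started from normalized $\nu_\eta^\pm$ is, with high probability, regular until its first return to $\Sigma_\eta$. Under normalized $\nu_\eta^+$, with high probability this return happens after time $1$, and $q(1)\ge\beta^{-3/4}$ and $\dot q(1)>0$.
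\end{lemma}
\begin{proof}
The first claim is a union bound over integer times.

Under the flux measures, Lemma~\ref{lem:flux}(ii) and Lipschitz dependence give $d\lesssim\beta^{-2/5}$ on $[0,1]$. By \eqref{eq:q},
\[
q(t)=-\eta\cosh\lambda t+\lambda^{-1}\dot q(0)\sinh\lambda t+O(\beta^{-4/5}t^2),
\]
and similarly for $\dot q$. Since $|\dot q(0)|\ge\beta^{-2/3}$, there is no return in $(0,1]$, and the last claim follows.

Now follow a trajectory sampled from $\mu$. The intervals between successive visits to $\Sigma_\eta$ have disjoint interiors. If the trajectory is not regular on one of them, then some integer time within distance $1$ of that interval is not good. Each such integer accounts for at most four intervals of length greater than $1$. We apply \eqref{eq:rice} over a long time and divide by its length. For every finite horizon $T'$ this gives
\[
\nu_\eta^\pm\bigl(\text{no return by time }1,\text{ and not regular up to the return or }T'\bigr)\le4\mu(x\text{ is not good}).
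\]
The right side is $o(\Gamma)$ and does not depend on $T'$.
\end{proof}

\section{Local decay with sparse potentials}\label{sec:linear}

This section is deterministic. For a nonempty set of times $B$ and $0\le\theta\le1/20$, define the weight
\[
\omega(t,j)\coloneqq\bigl(\max(4^j,1)+\operatorname{dist}(t,B)\bigr)^\theta .
\]
The norms $X_\omega$ and $Y_\omega$ are obtained by inserting $\omega$ into the $L^2_t$ norms. The factor $4^j$ is the time that the slowest waves spend in $A_j$. H\"older's inequality gives
\begin{equation}\label{eq:mult}
\norm{Ww}_{Y_\omega}\le\sup_{t,j}4^j[W(t)]_{j,3}\,\norm w_{X_\omega}.
\end{equation}
Given $j_0$, let $\Pi$ be the restriction to the annuli with $|j|\le j_0$. The next lemma is a weighted form of Kato's smoothing estimate for inverse-square potentials \cite{Ka,KY}.

\begin{lemma}\label{lem:kato}
The operator $K\colon Y_\omega\to X_\omega$ is bounded, uniformly in $B$, $\theta$ and the time interval. With the same uniformity, the norm of $K\Pi\I_I$ tends to zero with the measure of the set of times $I$.
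\end{lemma}
\begin{proof}
Consider the block $K_{jk}$ that maps functions on $A_k$ to functions on $A_j$. Give these the norms $2^{5k/2}\norm{[f]_{k,p'}}_{L^2_t}$ and $2^{j/2}\norm{[w]_{j,p}}_{L^2_t}$.

The Laplace transform of $G$ at $z$, $\operatorname{Re}z>0$, is
\[
\alpha^{-1}\sinh(\alpha\min(r,r'))\,e^{-\alpha\max(r,r')},\qquad\alpha=\sqrt{1+z^2},\quad\operatorname{Re}\alpha>0 .
\]
Its modulus is at most $\min(r,r')$. By Plancherel's theorem, for $p=2$ the block has norm $\lesssim2^{\min(j,k)-(j+k)/2}=2^{-|j-k|/2}$.

From $|G|\le1$ and \eqref{eq:Gtail} we get $\int_0^\infty\sup_{A_j\times A_k}|G|\dd t\lesssim2^{\max(j,k)}$. By Young's inequality, for $p=\infty$ the norm is $\lesssim2^{|j-k|/2}$. Interpolation gives the bound $2^{-|j-k|/6}$ for $p=3$.

To insert the weights, let $n=\max(j,k,0)$ and divide time into consecutive intervals $I_l$ of length $8\cdot4^n$. We claim that
\[
\norm{\I_{I_l}K_{jk}\I_{I_{l'}}}\lesssim2^{-|j-k|/6}\ip{l-l'}^{-3/2}.
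\]
For $|l-l'|\le1$ this was just shown. Otherwise \eqref{eq:Gtail} and Young's inequality give the better bound $2^{(j+k)/2-n}|l-l'|^{-3/2}$. For $t\in I_l$ and $t'\in I_{l'}$ we have
\[
\omega(t,j)/\omega(t',k)\lesssim\bigl(4^{|j-k|}\ip{l-l'}\bigr)^{1/20}.
\]
The product of the last two bounds is summable in $j-k$ and $l-l'$. This proves boundedness.

After restriction to $I$, each block also has norm at most $C_{jk}|I|^{1/2}$, because $|G|\le1$. Dominated convergence in the same sum proves the second claim.
\end{proof}

Fix $\eps_*>0$ such that $\eps_*\norm K\le1/2$ for all these weights. We say that a potential $W$ has \emph{active set} $\Act$ if
\[
4^j[W(t)]_{j,3}\lesssim1\ \text{ always},\qquad
4^j[W(t)]_{j,3}\le\eps_*\ \text{ if }t\notin\Act\text{ or }|j|>j_0 .
\]
We call $\Act$ \emph{sparse} if its intersection with any interval of length $\ell$ can be covered by $O(\log\beta)$ unit intervals.

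\begin{theorem}\label{thm:linear}
Let $W$ have active set $\Act$, and let $w=w_0+K(Ww)$ on a bounded interval $[0,T]$.
\begin{enumerate}
\item[(i)] If $w\in X$, then $\norm w_X\lesssim e^{C|\Act|}\norm{w_0}_X$.
\item[(ii)] Let $\omega=(\max(4^j,1)+t)^{1/40}$. If $\Act$ is sparse and $w\in X_\omega$, then $\norm w_{X_\omega}\le\beta^C\norm{w_0}_{X_\omega}$.
\end{enumerate}
The constants do not depend on $T$.
\end{theorem}
\begin{proof}
Write $W=W_0+W_1$ with $W_1=\I_\Act\Pi W$. By \eqref{eq:mult}, the Neumann series for $(1-KW_0)^{-1}$ converges for every weight. So $K_0\coloneqq(1-KW_0)^{-1}K$ is causal and satisfies both conclusions of Lemma~\ref{lem:kato}. With $g=W_1w$ and $w_1=(1-KW_0)^{-1}w_0$, we have
\[
w=w_1+K_0g,\qquad g=W_1w_1+W_1K_0g .
\]
It remains to bound $g$. It lives on finitely many annuli, so its norm is equivalent to a vector-valued $L^2_t$ norm. In case (ii) this norm carries the weight $\ip t^{1/40}$.

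(i) Divide $\Act$ into $O(1+|\Act|)$ consecutive pieces of small measure. The operator $W_1K_0$ is bounded and lower triangular, and its diagonal blocks have norm at most $1/2$. Solving piece by piece costs a constant factor each time.

(ii) Taking $B=I$ and $\theta=1/20$ shows that, without weights,
\begin{equation}\label{eq:offdiag}
\norm{\I_J\Pi K_0\Pi\I_I}\lesssim\operatorname{dist}(I,J)^{-1/20}.
\end{equation}
Let $\Lambda\simeq\ell^{1/2}$ be a power of two, and split $\Pi K_0\Pi=K_{\mathrm{near}}+K_{\mathrm{far}}$. The near part consists of the blocks between equal or adjacent dyadic time intervals of length $\Lambda$.

The far part is a sum over scales $2^n\ge\Lambda$ of blocks between non-adjacent dyadic intervals of length $2^n$ whose parents are adjacent. Each interval occurs in boundedly many such pairs, and on each pair the weight varies by a factor $O(2^{n/40})$. By \eqref{eq:offdiag}, the weighted norm of $K_{\mathrm{far}}$ is $O(\Lambda^{-1/40})$.

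Put two times of $\Act$ into the same \emph{cluster} if they are joined by a chain in $\Act$ with steps at most $2\Lambda$. A cluster of diameter greater than $\ell$ would contradict sparseness, since $\ell/\Lambda\gg\log\beta$. Each cluster therefore has measure $O(\log\beta)$.

The operator $W_1K_{\mathrm{near}}$ is causal and does not couple different clusters. It differs from $W_1K_0$ by $O(\Lambda^{-1/40})$, so the argument of (i) applies on each cluster. Hence $\norm{(1-W_1K_{\mathrm{near}})^{-1}}\le\beta^C$. As $\beta^C\Lambda^{-1/40}\to0$, the far part can be absorbed.
\end{proof}

We now fix $j_0$. Our potentials have the form $W=f_1^2+f_1f_2+f_2^2$, so that
\[
4^j[W]_{j,3}\le\tfrac32\bigl(|f_1|_j^2+|f_2|_j^2\bigr).
\]
Both functions will satisfy the bounds of Lemma~\ref{lem:regular}(i). For large $j_0$ and small $\eps$, the right side is at most $\eps_*$ when $|j|>j_0$. For $|j|\le j_0$ we have $|f|_j^6\lesssim\norm f_4^4\norm f_m^2$. So there is $\eps_0>0$, independent of $\eps$, such that
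\begin{equation}\label{eq:active}
\{t\colon\norm{f_1(t)}_4>\eps_0\text{ or }\norm{f_2(t)}_4>\eps_0\}\quad\text{is an active set for }W.
\end{equation}

\section{Dynamical correction}\label{sec:corr}

\subsection{Inside the well}

Away from the saddles, a regular trajectory follows a single finite-energy solution for the exponentially long time $\ell$. Set $\eps_1\coloneqq\min(a,b,\eps_0)/4$.

\begin{lemma}\label{lem:shadow}
Let $u$ be regular on $I=[t_0,t_1]$, where $|I|\le\ell$. Assume that $d(u)\ge a/2$ and $\norm u_4<s_*$ on $I$. Then there is a solution $\varphi$ of \eqref{eq:NLKG} on $I$ with energy at most $E+\delta$ such that
\[
\sup_I\norm{u-\varphi}_4\le\eps_1,\qquad\int_I\norm\varphi_4^4\dd t\lesssim1 .
\]
\end{lemma}
\begin{proof}
Take a time $s$ with $|s-t_0|\le1$ at which the state is good, and decompose that state as in \eqref{eq:decomp}. Let $\zeta$ and $\varphi$ be the trajectories with states $z$ and $h$ at time $s$. Since $z$ is quiet, on $[s,s+\ell+1]$ the function $\zeta$ is tame with constant $O(\eps)$ and $\sup_j|\zeta|_j\lesssim\eps$. The solution $\varphi$ is bounded in $\HH$.

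On $[s-1,s+1]$, Lipschitz dependence gives $\norm{u-\varphi}_m\lesssim\eps$. Let $t_*\le t_1$ be maximal such that $\norm{u-\varphi}_4\le\eps_1$ on $[t_0,t_*]$. On this interval $d(\varphi)\ge a/4$, and $\norm\varphi_4<s_*$ by Lemma~\ref{lem:regular}(ii). So $\varphi$ solves \eqref{eq:NLKG} there and obeys Lemma~\ref{lem:NS}(ii).

Suppose that $t_*<t_1$, so that $t_*>s+1$. The remainder $w=u-\zeta-\varphi$ has zero data at time $s$ and satisfies $w=Kf+K(Ww)$ on $[s,t_*]$, with the following choices.

On $[s,s+1]$ we take $W=0$ and let $f$ be the difference of the nonlinearities. Then $|f|\lesssim\eps m^3/r^3$, which is $O(\eps)$ in $Y$. After time $s+1$ we take
\[
W=u^2+u(\zeta+\varphi)+(\zeta+\varphi)^2,\qquad f=3\zeta(\zeta+\varphi)\varphi .
\]
Here \eqref{eq:mult} gives $\norm f_Y\lesssim\eps\norm\varphi_X\lesssim\eps$.

By \eqref{eq:active}, the times in $[s+1,t_*]$ with $\norm\varphi_4\ge\eps_0/2$ form an active set. Its measure is $O(1)$. Theorem~\ref{thm:linear}(i) applies, since the full source of $w$ is $O(m^3/r^3)$ and hence $w\in X$. We get $\norm w_X\lesssim\eps$. By \eqref{eq:interp}, $\norm{u(t_*)-\varphi(t_*)}_4\lesssim\eps^\kappa+\eps$. For small $\eps$ this contradicts the choice of $t_*$.
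\end{proof}

\begin{theorem}\label{thm:sparse}
Let $u$ be regular and lie in the closure of $\WW_\eta$ on an interval. Then the set of times in that interval with $\norm{u(t)}_4>\eps_0$ is sparse. If $u$ starts on $\Sigma_\eta$ with $\dot q<0$ and is regular until it leaves the well, then $\sigma_\eta>\ell$.
\end{theorem}
\begin{proof}
Call a maximal time interval on which $d(u)<\delta_0$ a \emph{stay}. During a stay, Lemma~\ref{lem:regular} gives $\eta\le-q\lesssim\delta_0$ and $-\ddot q\ge\frac12\lambda^2(-q)$. So $-q$ is strictly convex and grows exponentially on both sides of its minimum. Each stay therefore lasts $O(\log\beta)$.

In a window of length $\ell$, all times with $d(u)\le a/2$ belong to one stay. Otherwise the window would contain an interval on which $d(u)\ge a/2$, with equality at both ends and with $d(u)\ge\delta_0$ somewhere inside. On this interval $\norm u_4<s_*$ by Lemma~\ref{lem:regular}(ii). The solution $\varphi$ from Lemma~\ref{lem:shadow} would then violate Lemma~\ref{lem:NS}(i).

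The rest of the window consists of at most two intervals to which Lemma~\ref{lem:shadow} applies. There, $\norm{u(t)}_4>\eps_0$ implies $\norm\varphi_4\ge\eps_0/2$ within a fixed distance of $t$, by \eqref{eq:interp}. As $\int\norm\varphi_4^4\lesssim1$, such times are covered by $O(1)$ unit intervals. This proves sparseness.

For the last claim, convexity prevents a return to $\Sigma_\eta$ during the first stay. Since $d\le a/2$ on $\Sigma_\eta$, a return during another stay cannot happen by time $\ell$.
\end{proof}

\subsection{Beyond the saddle}

\begin{lemma}\label{lem:out}
For fixed $T$ we have $P_\beta(\sigma_\eta\le T/\Gamma,\ \tau>\sigma_\eta+C\log\beta)\to0$.
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:palm} and~\ref{lem:regular}(iv), we may assume that the exit is through $\Sigma_\eta$. By \eqref{eq:rice} and $P_\beta\le\mu$, it then suffices to show $\nu_\eta^+(\tau>C\log\beta)=o(\Gamma)$.

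Start from normalized $\nu_\eta^+$ and use Lemma~\ref{lem:palm}. After time $1$, the coordinate $q$ grows exponentially by Lemma~\ref{lem:regular}(iii), so there is no return while $d\le\delta_0$. Thus $d$ reaches $a/2$ at a time $t_1\lesssim\log\beta$. As $q(t_1)\gtrsim a$, it reaches $\delta_0$ at a time $t_2\le t_1+C$. At that time $\norm u_4\ge s_*+b/2$.

Let $\varphi$ be the trajectory of the part $h$ of a good state near time $t_1$. On any fixed time interval after $t_1$ it is $O(\eps)$-close to $u$. So $d(\varphi(t_1))\le a$, $d(\varphi(t_2))\ge\delta_0/2$ and $\norm{\varphi(t_2)}_4>s_*$.

Consider the times after $t_2$ and before $\norm\varphi_4$ reaches $M+1$. There $d(\varphi)>a$ by Lemma~\ref{lem:NS}(i), and hence $\norm\varphi_4\ge s_*+b$ by Lemma~\ref{lem:geom}. The virial identity of \cite{PS} gives
\[
\partial_{tt}\norm\varphi_2^2=4\norm{\dot\varphi}_2^2+\norm\varphi_4^4-4H(\varphi,\dot\varphi)\ge(s_*+b)^4-s_*^4-4\delta>0 .
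\]
Since $\norm\varphi_2$ is bounded, $\norm\varphi_4$ reaches $M+1$ within a bounded time that does not depend on $\eps$. By then $\norm u_4$ has reached $M$.
\end{proof}

\section{The exponential law}\label{sec:exp}

\subsection{Loss of memory}

\begin{theorem}\label{thm:forget}
Let $u$ and $u'$ be regular and lie in the closure of $\WW_\eta$ on $[0,t_*]$. Assume that their data satisfy $\norm{\ip r^2(x-x')}_\HH\lesssim1$. Then, for some $c_1>0$ independent of $\beta$ and $t_*$,
\[
\norm{u(t)-u'(t)}_4\le e^{-c_1\beta}\qquad\text{for }\ell\le t\le t_* .
\]
\end{theorem}
\begin{proof}
Both trajectories solve \eqref{eq:NLKG}. Their difference satisfies $w=w_0+K(Ww)$, where $w_0=S(t)(x-x')$ and $W=u^2+uu'+u'^2$. By \eqref{eq:active} and Theorem~\ref{thm:sparse}, $W$ has a sparse active set. Let $\omega$ be the weight of Theorem~\ref{thm:linear}(ii).

We first check that $\norm{w_0}_{X_\omega}\lesssim1$. By finite speed of propagation, $\ip r^2(w_0,\dot w_0)$ is bounded in $\HH$ for $t\le1$. This gives the bound on $[0,1]$. Let $\chi(t)$ be smooth, vanish near $0$, and equal $1$ for $t\ge1$. Then $\chi w_0=K(\chi''w_0+2\chi'\dot w_0)$, and this source is bounded in $Y_\omega$. Lemma~\ref{lem:kato} gives the bound for $t\ge1$.

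Next, $|Ww|=|u^3-u'^3|\lesssim m^3/r^3$, which lies in $Y_\omega$ on bounded intervals. So $w\in X_\omega$, and Theorem~\ref{thm:linear}(ii) gives $\norm w_{X_\omega}\le\beta^C$. For $t\ge\ell$ it follows that
\[
\norm w_{X([t-1,t])}\lesssim\beta^Ce^{-c_0\beta/40}.
\]
We conclude by \eqref{eq:interp}.
\end{proof}

Fix levels $\eta_-<\eta<\eta_+$ with $\eta\in[2\beta^{-3/4},3\beta^{-3/4}]$ and with gaps at least $\beta^{-3/4}/2$. Then $\WW_{\eta_+}\subset\WW_\eta\subset\WW_{\eta_-}$.

\begin{lemma}\label{lem:compare}
Fix $T,p>0$, and let $x$ and $x'$ be coupled as in Lemma~\ref{lem:flux}(iii). With probability at least $1-p-o(1)$,
\[
|\Gamma\sigma_\eta(x)\wedge T-\Gamma\sigma_\eta(x')\wedge T|\lesssim\Gamma\log\beta .
\]
\end{lemma}
\begin{proof}
Set $t_*=\min(\sigma_\eta(x),\sigma_{\eta_-}(x'),T/\Gamma)$. With high probability both trajectories are regular on $[0,t_*]$, and $t_*\ge\ell$. For $x'$ this follows from Lemmas~\ref{lem:palm} and~\ref{lem:good}. For $x$ it follows from Lemma~\ref{lem:palm} and Theorem~\ref{thm:sparse} in the case of the flux measure, and from absolute continuity in the other case.

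Theorem~\ref{thm:forget} now gives $\norm{u(t_*)-u'(t_*)}_4\le e^{-c_1\beta}$. This is much smaller than the gaps between the levels.

If $t_*=\sigma_{\eta_-}(x')$, then $u'(t_*)$ has $q=-\eta_-$ and $d=o(1)$ by Lemma~\ref{lem:regular}(iv). Then $u(t_*)$ would lie outside the closure of $\WW_\eta$, which is impossible. If $t_*=\sigma_\eta(x)$, the same reasoning shows that $u'(t_*)\notin\WW_{\eta_+}$. Therefore
\[
\Gamma\sigma_{\eta_+}(x')\wedge T\le\Gamma\sigma_\eta(x)\wedge T\le\Gamma\sigma_{\eta_-}(x')\wedge T .
\]
The quantity $\Gamma\sigma_\eta(x')\wedge T$ lies between the same bounds. Since $\sigma_{\eta_-}\le\tau$, Lemma~\ref{lem:out} at level $\eta_+$ shows that these bounds differ by $O(\Gamma\log\beta)$ with high probability.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:return}]
Existence up to time $\tau$ is contained in Lemma~\ref{lem:flow}. Let $F_\beta(t)\coloneqq P_\beta(\Gamma\sigma_\eta\le t)$, and use \eqref{eq:hitreturn} with $T=t/\Gamma$.

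The left side is $F_\beta(t)+o(1)$, by Lemmas~\ref{lem:flux}(i), \ref{lem:palm} and~\ref{lem:regular}(iv). By Lemma~\ref{lem:flux}(ii), the right side is $1+o(1)$ times the mean of $\Gamma\sigma_\eta\wedge t$ under normalized $\nu_\eta^-$. Since $p$ is arbitrary in Lemma~\ref{lem:compare}, this mean differs by $o(1)$ from the mean under $P_\beta$. Hence
\[
F_\beta(t)=\int_0^t\bigl(1-F_\beta(s)\bigr)\dd s+o(1)\qquad\text{for every }t .
\]
The error is bounded on bounded intervals. Gr\"onwall's inequality and dominated convergence give $F_\beta(t)\to1-e^{-t}$.

Lemma~\ref{lem:compare} transfers this limit law to normalized $\nu_\eta^-$, which proves Theorem~\ref{thm:return}. It also transfers it to all the initial laws of Theorem~\ref{thm:main}. For these laws, Lemma~\ref{lem:out} and absolute continuity allow us to replace $\sigma_\eta$ by $\tau$.
\end{proof}

\end{document}
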